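\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{intro}{Theorem}
\newtheorem*{bezdek}{Bezdek's Conjecture}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{claim}[equation]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Span}{span}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\UU}{\mathcal U}
\newcommand{\g}{\mathfrak g}

\begin{document}

\title{A proof of Bezdek's conjecture on convex bodies with symmetric sections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
K.~Bezdek conjectured in 1999 that a convex body in $\R^3$ must be a body of revolution or an ellipsoid once each of its planar sections has an axis of symmetry. We prove this conjecture, its affine variant, and their analogs for hyperplane reflections in every dimension $n\geq3$, with no regularity or alignment assumption. It suffices to test the hyperplanes that meet an arbitrarily small ball. Examples show that the ball cannot be shrunk to a point, and that the corresponding statement for reflections through subspaces of intermediate dimension is false.
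\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

It has been known since the work of H.~Brunn \cite{Brunn} in 1889 that central symmetry of all planar sections forces a convex body to be an ellipsoid. Axial symmetry is less restrictive, since the sections of every body of revolution have it too. In 1999, K.~Bezdek proposed that there are no further examples (see \cite[Conjectures~3.8 and~3.9]{AZ} for this statement and its affine variant):

\begin{bezdek}
A convex body in $\R^3$ whose planar sections are all axially symmetric is a body of revolution or an ellipsoid.
\end{bezdek}

M.A.~Alfonseca and B.~Zawalski \cite[Theorem~1]{AZ} reached this conclusion from the sections through a point $p$, under two additional hypotheses. The axes must pass through $p$, and the reflections must be \emph{aligned}, meaning that the directions they reverse are parallel to one fixed hyperplane.

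In this paper we prove the conjecture in full. By a \emph{mirror} of a convex body we mean an affine involution that preserves the body and whose fixed points form a hyperplane of its affine hull. The mirror is \emph{orthogonal} if it is an isometry. A \emph{body of $k$-revolution} is invariant under all isometries fixing some $k$-dimensional affine subspace pointwise, and its affine images are \emph{bodies of affine $k$-revolution}.

\begin{intro}\label{thm:main}
Let $K\subset\R^n$, $n\geq3$, be a convex body and let $\Omega\subset\R^n$ be a non-empty open set. If $K\cap H$ has a mirror for every hyperplane $H$ meeting both $\Omega$ and $\Int K$, then $K$ is a body of affine $(n-2)$-revolution. If these mirrors can be chosen orthogonal, then $K$ is a body of $(n-2)$-revolution or an ellipsoid.
\end{intro}

\noindent The case $n=3$, $\Omega=\R^3$ gives Bezdek's conjecture and its affine variant. We obtain the same for larger groups:

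\begin{intro}\label{thm:rev}
Let $K$ and $\Omega$ be as above and let $0\leq k\leq n-3$. If $K\cap H$ is a body of (affine) $k$-revolution for every hyperplane $H$ meeting both $\Omega$ and $\Int K$, then $K$ is a body of (affine) $k$-revolution.
\end{intro}

\noindent Both results follow from a property shared by all convex bodies:

\begin{intro}\label{thm:ext}
Let $K\subset\R^n$, $n\geq3$, be a convex body and let $\Omega\subset\R^n$ be a non-empty open set. There is a non-empty open set $\UU$ of hyperplanes meeting both $\Omega$ and $\Int K$ such that, for $H\in\UU$, every mirror of $K\cap H$ is the restriction of a mirror of $K$.
\end{intro}

\noindent Finally, we show that Theorem~\ref{thm:main} is sharp in two respects. A \emph{body of $k$-reflection} is one invariant under the orthogonal reflection through some $k$-dimensional affine subspace.

\begin{intro}\label{thm:ex}
\textup{(a)} For $n\geq3$ there is a smooth convex body in $\R^n$, not symmetric about the origin and with finitely many affine symmetries, whose hyperplane sections through the origin are bodies of $k$-reflection for every $1\leq k\leq n-2$, with the reflections fixing the origin.

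\textup{(b)} For $1\leq k\leq n-3$ there is a convex body in $\R^n$ that is not a body of affine $k$-revolution, although all its hyperplane sections are bodies of $k$-reflection.
\end{intro}

The idea of the proof is to differentiate the mirror of a section with respect to the cutting hyperplane. This shows that the direction of the mirror persists as long as the hyperplane stays parallel to it. Tilting the hyperplane in the remaining way produces an affine vector field that is tangent to $\partial K$ near the section and whose trajectories lie on conics. We then choose the section so that it has as few tangent fields as possible. For such a section the conics must be ellipses, and the field must be tangent to all of $\partial K$.

Section~\ref{sec:def} fixes the terminology, and Section~\ref{sec:hist} reviews earlier work. Section~\ref{sec:fields} introduces tangent fields and reduces Theorem~\ref{thm:ext} to three propositions. Section~\ref{sec:pass} derives Theorems~\ref{thm:main} and~\ref{thm:rev} from Theorem~\ref{thm:ext}. The propositions and Theorem~\ref{thm:ex} are proved in Section~\ref{sec:proofs}, and Section~\ref{sec:notes} records what remains open.

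\section{Definitions and basic concepts}\label{sec:def}

A \emph{convex body} in an affine space is a compact convex set having interior points. Its group of affine symmetries, denoted by $\Sym(\cdot)$, is compact, fixes the centroid, and preserves some inner product. A boundary point is \emph{smooth} if it has a unique outer unit normal. We use the following standard facts (see \cite{Schneider}): almost every boundary point is smooth, the normal is continuous on the set of smooth points, and every normal cone is generated by limits of normals at smooth points.

Throughout, $K\subset\R^n$, $n\geq3$, is a convex body and $\Omega\subset\R^n$ is open and non-empty. We write $\HH$ for the manifold of hyperplanes meeting $\Int K$, and $\HH_\Omega$ for the open subset of those that also meet $\Omega$. Note that if $H\in\HH$ meets an open subset of $\partial K$, then so does every hyperplane close to $H$. The linear part of an affine map $J$ is denoted by $dJ$.

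A \emph{direction} of a mirror is a non-zero vector reversed by its linear part. A mirror of a given body is determined by its direction, because it fixes the midpoints of the chords in that direction.

\begin{lemma}\label{lem:blocks}
Let $S$ be a convex body and $\Gamma=\Sym(S)$. The directions of mirrors of $S$ are exactly the non-zero vectors of finitely many linear subspaces with pairwise trivial intersections, which we call the \emph{blocks} of $S$. If $v$ lies in a block $E$ and $Y\in\Lie\Gamma$, then $dY(v)\in E$.
\end{lemma}

\begin{proof}
We may assume that $\Gamma$ is a group of orthogonal matrices. For a unit mirror direction $v$ put $r_v=I-2vv^\top$, $v\wedge w=wv^\top-vw^\top$, and $E_v=\{w\mid v\wedge w\in\Lie\Gamma\}$. The rotations $\exp(v\wedge w)$, $w\in E_v$, preserve $E_v$ and carry $v$ to any unit vector $v'\in E_v$. Hence $v'$ is a mirror direction and $E_{v'}=E_v$. If $v'\neq v$ is a unit mirror direction close to $v$, then $\log(r_{v'}r_v)\in\Lie\Gamma$ is a non-zero multiple of $v\wedge v'$, so $v'\in E_v$. By compactness there are finitely many spaces $E_v$. The last assertion follows from $Y-r_vYr_v=2\,v\wedge Yv$.
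\end{proof}

\noindent The mirrors with directions in a subspace of a block generate the orthogonal group of that subspace, with respect to the invariant inner product. Thus an $N$-dimensional body is a body of affine $k$-revolution if and only if it has a block of dimension at least $N-k$.

\section{Historical background and known results}\label{sec:hist}

\subsection{Reflections}

For central symmetry, the False Center Theorem of P.W.~Aitchison, C.M.~Petty and C.A.~Rogers (1971) \cite{APR} and D.G.~Larman (1974) \cite{Larman} needs only the sections through one point, provided that it is not a center of $K$. For axial symmetry, L.~Montejano (2004) \cite{Montejano} observed that the central sections of the convex hull of two concentric unit disks are all symmetric. He also proved that if all sections through an interior point are axially symmetric, then one of them is a disk.

Later positive results restrict the position of the axes. This is the case in the work of J.~Jer\'onimo-Castro, Montejano and E.~Morales-Amaya (2011) \cite{JMM}, of Alfonseca, M.~Cordier, Jer\'onimo-Castro and Morales-Amaya (2024) \cite{ACJM}, of Morales-Amaya (2025) \cite{Morales}, and in \cite{AZ}.

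Closest to our approach is a theorem of J.L.~Arocha, J.~Bracho and Montejano (2022) \cite[Theorem~1]{ABM}. They obtained the orthogonal conclusion of Theorem~\ref{thm:main} by \emph{assuming} that, for an open set of hyperplanes, an orthogonal mirror of the section extends to a mirror of $K$. Theorem~\ref{thm:ext} supplies this assumption.

In \cite[Question~3.12]{AZ} it is asked whether a body all of whose hyperplane sections are bodies of (affine) $k$-reflection must be a body of (affine) $k$-revolution or an ellipsoid. By the False Center Theorem and Theorems~\ref{thm:main} and~\ref{thm:ex}(b), the answer is positive precisely for $k=0$ and $k=n-2$. Theorem~\ref{thm:ex}(a) answers the one-point version \cite[Question~3.11]{AZ} negatively for every $k\geq1$.

\subsection{Rotations}

G.~Bor, L.~Hern\'andez-Lamoneda, V.~Jim\'enez-Desantiago and Montejano (2021) \cite{BHJM} asked whether bodies of revolution in $\R^n$, $n\geq4$, are recognized by their sections through one point. Zawalski (2024) \cite{Zawalski} confirmed this for bodies of class $C^3$ when the axes pass through that point. Theorem~\ref{thm:rev} needs neither condition, but it uses a neighborhood of the point.

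The device of differentiating linear equivalences between sections, in order to obtain polynomial vector fields tangent to a section, appears in the work of S.~Ivanov, D.~Mamaev and A.~Nordskova (2023) \cite{IMN} on Banach's isometric subspace problem. Our first variation formula is in the same spirit.

\section{Tangent affine vector fields}\label{sec:fields}

An affine vector field $Y$ on $\R^n$ is \emph{tangent} on an open set $W\subset\partial K$ if $Y(p)\cdot\nu=0$ for every $p\in W$ and every outer normal $\nu$ at $p$. Let $\g_p$ be the linear space of affine fields tangent on some neighborhood of $p$, and put
$$A_Y=\{p\in\partial K\mid Y\in\g_p\},\qquad B_Y=\partial K\setminus A_Y.$$
We call $Y$ \emph{global} if the compact set $B_Y$ is empty. Let $\mathcal R\subset\partial K$ be the open set of points near which $p\mapsto\g_p$ is constant.

\begin{lemma}\label{lem:tangent}
The following hold for a convex body of any dimension at least $2$.
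\begin{enumerate}
\item[(a)] Tangency on $W$ need only be checked on a dense set of smooth points of $W$. In particular, $B_Y$ has non-empty interior in $\partial K$ unless $Y$ is global.
\item[(b)] The set $\mathcal R$ is dense in $\partial K$.
\item[(c)] A trajectory of $Y$ starting in $A_Y$ stays in $\partial K$ until it reaches $B_Y$. Along a trajectory in $A_Y$ the space $\g_p$ is constant, and if one of its points lies in $\mathcal R$, then all do.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from the facts recalled in Section~\ref{sec:def}. Since $\g_p$ has finite dimension, $\g_p\subset\g_q$ for $q$ near $p$. So a point maximizing $\dim\g_p$ in a given open set lies in $\mathcal R$, which proves (b).

For (c), write $K$ locally as the epigraph of a convex function $f$, and accordingly $Y=(Y',Y_n)$. Tangency means that the one-sided derivatives of $f$ along $\pm Y'$ equal $\pm Y_n$. Hence, if $\xi(t)$ solves the Lipschitz equation $\dot\xi=Y'(\xi,f(\xi))$, then $(\xi(t),f(\xi(t)))$ is a trajectory of $Y$. Thus the flow $\phi_t$ of $Y$ restricts to a local flow on $A_Y$. For small $t$ we get $\g_p\subset\g_{\phi_tp}=(\phi_t)_*\g_p$, with equality by dimension. Applying this also to neighboring trajectories gives the last assertion.
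\end{proof}

For $H\in\HH$ put
$$\g(H)=\bigcap_{p\in H\cap\mathcal R}\g_p,$$
where an empty intersection means the space of all affine fields. Finitely many points suffice in this intersection, so $\g(H')\subset\g(H)$ for $H'$ near $H$.

\begin{definition}
A hyperplane $H\in\HH$ is \emph{stable} if $\g(\cdot)$ is constant near $H$. A hyperplane $H\in\HH_\Omega$ is \emph{minimal} if no $H'\in\HH_\Omega$ satisfies $\g(H')\subsetneq\g(H)$.
\end{definition}

\noindent Minimizing $\dim\g(H)$ over an open set shows that stable hyperplanes are dense. Minimal hyperplanes are stable and form an open set. Moreover,
\begin{equation}\label{eq:stable}
H\cap\partial K\subset A_Y\qquad\text{whenever $H$ is stable and $Y\in\g(H)$.}
\end{equation}
Indeed, each point of $\mathcal R$ close to $H$ lies on a hyperplane close to $H$, and Lemma~\ref{lem:tangent}(a),(b) applies.

\begin{definition}
Let $H\in\HH$ and let $\sigma$ be a mirror of $K\cap H$. Affine coordinates $(x,y,z)\in\R\times\R^{n-2}\times\R$ are \emph{adapted} to $(H,\sigma)$ if $H=\{z=0\}$ and $\sigma(x,y,0)=(-x,y,0)$. A \emph{turning field} for $(H,\sigma)$ is a field that is tangent on a neighborhood of $H\cap\partial K$ and, in some adapted coordinates, has the form
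\begin{equation}\label{eq:X}
X=(\ell(y)+bz)\,\partial_x+x\,\partial_z,\qquad \ell\text{ affine},\ b\in\R.
\end{equation}
Any field that has the form \eqref{eq:X} with $b<0$ in some affine coordinates is called a \emph{rotation field}.
\end{definition}

\noindent The field \eqref{eq:X} preserves $y$ and $x^2-2\ell(y)z-bz^2$. For $b<0$ its flow is periodic, and in a suitable Euclidean structure it consists of the rotations about an affine subspace of codimension $2$.

In adapted coordinates we always write
$$K\cap H=\{(x,y,0)\mid y\in D,\ |x|\leq g(y)\},\qquad G=g^2,$$
where $D\subset\R^{n-2}$ is a convex body and $g$ is concave. We call $G|_{\Int D}$ the \emph{profile} of $(H,\sigma)$. It is positive, locally Lipschitz, and well defined up to a positive factor and an affine change of $y$.

\subsection{The proof scheme}

Theorem~\ref{thm:ext} rests on three propositions.

\begin{proposition}\label{prop:local}
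Every non-empty open subset of $\HH$ contains a non-empty open set $\UU$ such that, among the pairs $(H,\sigma)$ with $H\in\UU$ and $\sigma$ a mirror of $K\cap H$, those having a turning field are dense.
\end{proposition}

\begin{proposition}\label{prop:elliptic}
If $H$ is minimal, then $b<0$ for every turning field \eqref{eq:X} for a pair $(H,\sigma)$.
\end{proposition}

\begin{proposition}\label{prop:global}
There is $H\in\HH_\Omega$ such that every rotation field in $\g(H)$ is global.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:ext}]
The property in Proposition~\ref{prop:global} survives when $\g(H)$ decreases, so some minimal hyperplane $H_0$ has it. Apply Proposition~\ref{prop:local} to a neighborhood of $H_0$ in $\HH_\Omega$ on which $\g(\cdot)$ is constant. Let $H\in\UU$ and let $X$ be a turning field for $(H,\sigma)$. Then $X\in\g(H)=\g(H_0)$, and $b<0$ by Proposition~\ref{prop:elliptic}. So $X$ is global, and $\partial K$ is a union of its trajectories. The map $(x,y,z)\mapsto(-x,y,z)$ preserves each trajectory, hence it is a mirror of $K$ extending $\sigma$. Such pairs $(H,\sigma)$ are dense and the mirrors of $K$ form a compact set, so the conclusion holds for all pairs with $H\in\UU$.
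\end{proof}

\section{Passing to the affine and orthogonal variants}\label{sec:pass}

For $k=n-2$, the orthogonal part of the following argument amounts to \cite[Theorem~1]{ABM}.

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:rev}]
We treat Theorem~\ref{thm:main} as the case $k=n-2$ and put $m=n-1-k\geq1$. Choose a positive definite matrix $M$ such that $\Sym(K)$ preserves the inner product $Mu\cdot v$. The mirror of $K$ with direction $v$ then fixes the hyperplane through the centroid with normal $Mv$. Take $\UU$ from Theorem~\ref{thm:ext} and choose $H\in\UU$ whose unit normal $h$ satisfies:
\begin{enumerate}
\item[(i)] $h$ is not orthogonal to any non-zero space of the form $E$ or $E\cap\ker(M-\lambda)$, where $E$ is a block of $K$;
\item[(ii)] $h$ is not parallel to any non-zero vector $Mv-(Mv\cdot v)v$, where $v$ is a unit vector in a block $E\neq\R^n$.
\end{enumerate}
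This is possible, as we exclude only finitely many smooth images of manifolds of dimension at most $n-2$ from $\mathbb S^{n-1}$.

By hypothesis there is an $m$-dimensional space $F\subset h^\perp$ whose non-zero vectors are mirror directions of $K\cap H$, and hence of $K$. By Lemma~\ref{lem:blocks}, $F$ lies in a single block $E$ of $K$. By (i), $\dim E\geq m+1=n-k$. This proves the affine statements.

Suppose now that the mirrors of $K\cap H$ with directions in $F$ are orthogonal. Then $Mv\in\Span(v,h)$ for $v\in F$. So each non-zero vector of $F$ is an eigenvector of the compression of $M$ to $h^\perp$, and there is one $\lambda$ with $(M-\lambda)F\subset\R h$. If $(M-\lambda)F=0$, then $E\cap\ker(M-\lambda)$ has dimension at least $m+1$ by (i). The mirrors of $K$ with directions in this space are orthogonal, so $K$ is a body of $k$-revolution.

If $E\neq\R^n$, then $(M-\lambda)F=0$ by (ii). If $E=\R^n$, then $K$ is an ellipsoid, which finishes Theorem~\ref{thm:main}. If in addition $m\geq2$, then $M-\lambda$ has non-trivial kernel, and by (i) its range does not contain $h$. So again $(M-\lambda)F=0$, which finishes Theorem~\ref{thm:rev}.
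\end{proof}

\section{Proofs of the remaining results}\label{sec:proofs}

\subsection{Proof of Proposition~\ref{prop:local}}

We begin by making the symmetries depend regularly on the hyperplane.

\begin{lemma}\label{lem:frames}
Every non-empty open subset of $\HH$ contains a set $\UU$ with the following properties. In some Cartesian coordinates, $\UU$ consists of the graphs of the affine functions $\R^{n-1}\to\R$ belonging to an open ball. There are a closed group $\Gamma\leq\mathrm O(n-1)$ and affine isomorphisms $J_H:\R^{n-1}\to H$, Lipschitz in $H\in\UU$ together with their inverses, such that $\Sym(K\cap H)=J_H\Gamma J_H^{-1}$.
\end{lemma}

\begin{proof}
Shrink the given set so that its members are graphs, and project the sections to $\R^{n-1}$. Since the hyperplanes meet $\Int K$, the projected sections are locally Lipschitz in $H$ for the Hausdorff metric, so their moments are locally Lipschitz too. Subtract the centroid and apply the inverse square root of the covariance matrix. This locally Lipschitz normalization gives bodies $S_H$ with $\Sym(S_H)\leq\mathrm O(n-1)$.

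Let $\mu_N(H)$ be the functional $P\mapsto\int_{S_H}P$ on polynomials of degree at most $N$, and let $\Gamma_N(H)$ be its stabilizer in $\mathrm O(n-1)$. Moments determine a body, so these groups decrease to $\Sym(S_H)$ as $N\to\infty$. Choose $H_0$ and $N$ so that $\Gamma=\Gamma_N(H_0)$ has the least possible dimension and, subject to this, the fewest components.

For an invariant inner product, the nearest-point projection onto the orbit of $\mu_N(H_0)$ is smooth and equivariant near that orbit. For $H$ near $H_0$ it sends $\mu_N(H)$ to $u_H\mu_N(H_0)$, where $u_H\in\mathrm O(n-1)$ can be chosen Lipschitz in $H$. By equivariance, $u_H^{-1}\Gamma_{N'}(H)u_H\leq\Gamma$ for all $N'\geq N$, and equality holds by the choice of $\Gamma$. Hence $\Sym(u_H^{-1}S_H)=\Gamma$, and the lemma follows.
\end{proof}

Fix such a set $\UU$. If the sections have no mirrors, there is nothing to prove. Otherwise fix one of the common blocks $E$ of the bodies $J_H^{-1}(K\cap H)$ and put $E(H)=dJ_H(E)$. For $e\in E\setminus\{0\}$, let $\sigma_{H,e}$ be the mirror of $K\cap H$ with direction $dJ_H(e)$. We must approximate each pair $(H,\sigma_{H,e})$ by pairs having turning fields. For fixed $H$ these mirrors are conjugate in $\Sym(K\cap H)$, so they have the same profile, which we call the profile of $H$.

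\subsubsection*{The first variation}
For almost every $H\in\UU$, the map $J$ is differentiable at $H$, and almost every point of $H\cap\partial K$ is a smooth point of $\partial K$. This follows from Rademacher's theorem and the coarea inequality. Fix such an $H$, a mirror $\sigma=\sigma_{H,e}$, and adapted coordinates.

Write $K=\{f_-(y,z)\leq x\leq f_+(y,z)\}$ and $\Phi=(x-f_+)(x-f_-)$. For almost every $y\in\Int D$, both $f_\pm$ are differentiable at $(y,0)$, and
$$\Phi(x,y,0)=x^2-G(y),\qquad\partial_z\Phi(x,y,0)=\chi(y)-2x\psi(y),$$
where $\psi=\frac12\partial_z(f_++f_-)$ and $\chi=\partial_z(f_+f_-)$ at $z=0$. Consider hyperplanes
\begin{equation}\label{eq:Hi}
H_i=\{z=\varepsilon_ia^{(i)}(x,y)\},\qquad\varepsilon_i\downarrow0,\qquad a^{(i)}\to a=a_0(y)+a_1x,
\end{equation}
with $a^{(i)}$ affine, and identify them with $H$ by projecting along $\partial_z$. Put $\sigma_i=\sigma_{H_i,e}$ and $\tau_i=\frac12(\mathrm{id}+\sigma_i\sigma)$. Then $\sigma_i\tau_i=\tau_i\sigma$ and $\tau_i=\mathrm{id}+\varepsilon_iY+o(\varepsilon_i)$ for an affine field $Y$. Differentiating $\sigma_i^2=\mathrm{id}$ gives $\sigma Y\sigma=-Y$, that is,
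$$Y=\alpha(y)\,\partial_x+x\,\partial_w,\qquad\alpha\text{ affine},\ w\in\R^{n-2}.$$

The body $S_i=\tau_i^{-1}(K\cap H_i)$ is symmetric under $\sigma$ and lies within distance $O(\varepsilon_i)$ of $K\cap H$. Its profile $G_i$ is the profile of $H_i$, and $G_i-G=O(\varepsilon_i)$ locally uniformly on $\Int D$. The function $\Phi$ vanishes at the two points of $H_i$ lying over $\tau_i(\pm\sqrt{G_i(y)},y)$. For almost every $y$, expanding it gives
$$G_i-G+\varepsilon_i\big[x(2\alpha-\partial_wG)+(a_0+a_1x)(\chi-2x\psi)\big]=o(\varepsilon_i)\qquad\text{at }x=\pm g(y).$$
Subtracting and adding these two relations, we obtain
\begin{align}
2a_0\psi-a_1\chi&=2\alpha-\partial_wG,\label{eq:odd}\\
(G_i-G)/\varepsilon_i&\to2a_1\psi G-a_0\chi\label{eq:even}
\end{align}
almost everywhere. By bounded convergence, \eqref{eq:even} also holds in the sense of distributions.

\begin{claim}\label{cl:const}
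For almost every $H\in\UU$ and every $e$, the function $\psi$ is almost everywhere constant.
\end{claim}

\begin{proof}
Put $d=n-2$, let $\mathcal A$ be the space of affine functions of $y$, and let $\mathcal T=\mathcal A+\{\partial_wG\mid w\in\R^d\}$. By \eqref{eq:odd} with $a_1=0$, we have $\psi\mathcal A\subset\mathcal T$. We first show that if $\psi$ is not constant, then the profile is of one of two types:
\begin{enumerate}
\item[(I)] $G$ is a polynomial of degree exactly $3$;
\item[(II)] $d=1$ and $G=P+c\log|L|$, where $P$ is a polynomial of degree at most $2$, $c\neq0$, and $L\in\mathcal A$ is non-constant.
\end{enumerate}
Since $\dim\mathcal A=d+1>\dim\mathcal T/\mathcal A$, the map $\mathcal A\to\mathcal T/\mathcal A$ given by multiplication by $\psi$ kills some $L\neq0$. So $\psi=\beta/L$ with $\beta\in\mathcal A$, and $\beta,L$ are linearly independent. For $a_0\in\mathcal A$, the function $a_0\beta/L$ is then affine only if $a_0\in\R L$. The map therefore has rank $d$, which gives
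$$\mathcal T=\mathcal A+\psi\mathcal A\qquad\text{and}\qquad\partial_wG\notin\mathcal A\quad\text{for }w\neq0.$$
In particular $\partial_jG=q_j/L$ with polynomials $q_j$ of degree at most $2$. If $L$ is constant, we get type (I). Otherwise we may take $L=y_1$. If $d\geq2$, equality of mixed derivatives gives $q_2=y_1(\partial_1q_2-\partial_2q_1)$, so $\partial_2G\in\mathcal A$, a contradiction. Hence $d=1$, and we get type (II).

Let $\mathcal E$ be the set of hyperplanes in $\UU$ whose profile has a given one of these types. Almost every $H\in\mathcal E$ is a density point of $\overline{\mathcal E}$. For such $H$ there is a sequence \eqref{eq:Hi} in $\mathcal E$ with $a=x$. By \eqref{eq:even}, $(G_i-G)/\varepsilon_i\to2\psi G$.

In type (I), it follows that $\psi G$ is a polynomial of degree at most $3$. Since $\psi\in\mathcal T$ is a polynomial, it is constant.

In type (II), there are $L_i\in\mathcal A$ of norm one such that $L_iG_i'$ is a polynomial of degree at most $2$. We may assume that $L_i\to L_\infty\neq0$. The functions $L_i(G_i'-G')/\varepsilon_i$ lie in $\Span(1,y,y^2,G',yG')$, a finite-dimensional space of rational functions. So their limit $2L_\infty(\psi G)'$ is rational. As $G'$ and $\psi\in\mathcal T$ are rational, so is $\psi'G$. But $G$ is not rational, whence $\psi'=0$.
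\end{proof}

For a non-zero vector $v$, let $\UU_v$ be the set of hyperplanes in $\UU$ parallel to $v$. In the chart of Lemma~\ref{lem:frames} it is empty or a hyperplane section of a ball, so it is convex.

\begin{claim}\label{cl:persist}
If $0\neq v\in E(H)$ for some $H\in\UU$, then $v\in E(H')$ for every $H'\in\UU_v$.
\end{claim}

\begin{proof}
Work first at a hyperplane $H$ where the first variation and Claim~\ref{cl:const} apply, and take $a_1=0$. We show that $w\in E(H)$. The field $\tilde Y=(\alpha-a_0\psi)\partial_x+x\partial_w$ on $H$ is affine, and by \eqref{eq:odd} it annihilates $x^2-G$ almost everywhere. So it is tangent to the boundary of the section over $\Int D$.

Outside the closure of that part, almost every boundary point $p=(x,y,0)$ of the section is a smooth point of $\partial K$ with $y\in\partial D$ and $0<|x|<g(y)$. Both $p$ and $\sigma p$ lie inside one segment of $\partial K$, so they have the same unique normal $(0,\nu,\nu_z)$. Choose $(x_i,y_i)\in\partial S_i$ within $O(\varepsilon_i)$ of $(x,y)$. The points of $H_i$ over $\tau_i(\pm x_i,y_i)$ belong to $\partial K$, so
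$$\nu\cdot(y_i-y)+\varepsilon_i\big(\pm x\,\nu\cdot w+a_0(y)\nu_z\big)=o(\varepsilon_i).$$
Hence $\nu\cdot w=0$, and $\tilde Y$ is tangent at $p$ as well. By Lemma~\ref{lem:tangent} applied to the section, $\tilde Y\in\Lie\Sym(K\cap H)$. Lemma~\ref{lem:blocks} now gives $w=d\tilde Y(\partial_x)\in E(H)$.

Let $\Pi=\Pi(H)$ be the orthogonal projection of $\R^n$ onto $E(H)^\perp$, which is Lipschitz in $H$. As $a_1=0$, the mirror $\sigma_{H_i,e}$ has direction $\partial_x+\varepsilon_iw+o(\varepsilon_i)$ in $\R^n$. Since $w\in E(H)$, we get $\Pi(H_i)\partial_x=o(\varepsilon_i)$. The vector $e$ was arbitrary, so at almost every $H$,
\begin{equation}\label{eq:Pi}
(\partial_a\Pi)v=0\qquad\text{whenever }v\in E(H)\text{ and }da(v)=0.
\end{equation}
The condition $da(v)=0$ says that the variation $a$ is tangent to $\UU_v$. We may therefore read \eqref{eq:Pi} in the fixed chart of Lemma~\ref{lem:frames}.

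Now let $v$ be any unit vector parallel to such an $H$, and let $da(v)=0$. We claim that
\begin{equation}\label{eq:gronwall}
\|(\partial_a\Pi)v\|\leq C\|a\|\,\|\Pi v\|,
\end{equation}
with $C$ independent of $H$, $v$ and $a$. This is clear if $\|\Pi v\|\geq\frac12$. Otherwise $v'=v-\Pi v\in E(H)$ has length at least $\frac12$, and $da(v')=-da(\Pi v)$. So $a=a'+a''$ with $da'(v')=0$ and $\|a''\|=O(\|a\|\,\|\Pi v\|)$. By \eqref{eq:Pi}, $(\partial_a\Pi)v=(\partial_{a''}\Pi)v'+(\partial_a\Pi)\Pi v$, which gives \eqref{eq:gronwall}.

By Fubini's theorem, for almost every $v$ the inequality \eqref{eq:gronwall} holds almost everywhere on $\UU_v$. For such $v$, Gr\"onwall's inequality yields
$$\|\Pi(H')v\|\leq\exp\big(C\operatorname{dist}(H,H')\big)\,\|\Pi(H)v\|\qquad\text{for all }H,H'\in\UU_v.$$
By continuity this holds for every $v$, and the claim follows.
\end{proof}

\begin{claim}\label{cl:R}
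For $v$ as in Claim~\ref{cl:persist}, there is an affine reflection $R_v$ of $\R^n$ through a hyperplane, with direction $v$, that restricts to a mirror of $K\cap H'$ for every $H'\in\UU_v$.
\end{claim}

\begin{proof}
Let $Q\subset\R^{n-1}$ be the interior of the projection of $K$ along $v$, and let $m:Q\to\R$ give the heights of the midpoints of the chords parallel to $v$. The set $\UU_v$ projects to a connected open family of hyperplanes $h\subset\R^{n-1}$ meeting $Q$. By Claim~\ref{cl:persist}, $m$ is affine on each $h\cap Q$. We need a single affine function that agrees with $m$ on all these sets.

Given $h_1$ in the family, take another member $h_2$ crossing it inside $Q$. Some affine function $L$ agrees with $m$ on $(h_1\cup h_2)\cap Q$. If a member $h_3$ crosses $h_1$ and $h_2$ inside $Q$ along two different subspaces, then these subspaces affinely span $h_3$, so $m=L$ on $h_3\cap Q$. Such $h_3$ form a non-empty open set. Thus $m=L$ on an open subset of $Q$ meeting $h_1$, and hence on $h\cap Q$ for all $h$ near $h_1$. This property determines $L$, so by connectedness $L$ does not depend on $h_1$.
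\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Take any pair $(H,\sigma_{H,e})$ and adapted coordinates. For small $t$ put $H_t=\{z=tx\}$, $v_t=dJ_{H_t}(e)$ and $R_t=R_{v_t}$. The map $R_t$ is determined by its restrictions to $H_t$ and to $\{z=tx+\delta\}$, for a small fixed $\delta\neq0$. By Lemma~\ref{lem:frames} these are Lipschitz in $t$. So $R_t$ is differentiable at some arbitrarily small $t$. Fix such a $t$ and put $X=\frac12\dot R_tR_t$.

Every point close to $H_t\cap\partial K$ lies on a hyperplane in $\UU_{v_s}$ when $s$ is close to $t$. Hence for $p\in\partial K$ near $H_t$, the curve $s\mapsto R_sR_tp$ stays in $\partial K$ for $s$ near $t$. Its velocity at $s=t$ is $2X(p)$, so $X$ is tangent near $H_t\cap\partial K$.

Let $\tilde x$ be the affine function that vanishes on the fixed hyperplane of $R_t$ and satisfies $d\tilde x(v_t)=1$. As in the first variation, $X=\alpha\,\partial_{v_t}+\tilde x\,\partial_w$, where $\alpha$ is an $R_t$-invariant affine function and $d\tilde x(w)=0$. Moreover, $R_s$ has direction $v_t+(s-t)w+o(s-t)$. This direction is parallel to $H_s$, so $(dz-t\,dx)(w)=dx(v_t)\neq0$. Thus $w$ is transversal to $H_t$. Complete $\tilde x$ to coordinates with $H_t=\{\tilde z=0\}$, $\partial_{\tilde x}=v_t$ and $\partial_{\tilde z}=w$. They are adapted to $(H_t,\sigma_{H_t,e})$, and in them $X$ has the form \eqref{eq:X}.
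\end{proof}

\subsection{Proof of Proposition~\ref{prop:elliptic}}

Suppose that $b\geq0$. We will tilt $H$ until it touches $B_X$, in such a way that $\g(H)$ does not increase, and then contradict \eqref{eq:stable}.

\subsubsection*{Normalization}
Let $y_1\in\Int D$. By Lemma~\ref{lem:tangent}(c), near $(g(y_1),y_1,0)$ the boundary of $K$ is the graph
$$x=\sqrt{G(y)+2\ell(y)z+bz^2},$$
so this function is concave near $(y_1,0)$. If $\ell(y_1)=0$, then concavity in $z$ forces $b=0$, and the function is constant on a segment $\{y=y_1,\ |z|<\delta\}$. A concave function has the same directional derivatives at all points of such an open segment, so $d\ell=0$. Thus $\ell$ is either identically zero or has no zero in $\Int D$.

Fix $o=(x_0,y_0,0)\in H\cap\Omega$. Changing the signs of $z$, $x$ and $X$ as necessary, we may assume that $\ell\geq0$ on $D$ and $x_0\geq0$.

\subsubsection*{Tilting}
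Put $a_t=z-t(x_0-x)$ and $H_t=\{a_t=0\}$ for $0\leq t<T$, where $T=b^{-1/2}\in(0,\infty]$. All these hyperplanes contain $o$. For $p=(x_p,y_p,0)\in H\cap\partial K$ with $x_p\neq0$, consider the curve
$$C_p=\{y=y_p,\ x^2-2\ell(y_p)z-bz^2-x_p^2=0,\ x\neq0\},$$
which is locally a trajectory of $X$. Substituting $z=t(x_0-x)$ in its equation gives a quadratic polynomial in $x$ with leading coefficient $1-bt^2>0$ and negative constant term. It has two simple roots of opposite signs. So $H_t$ crosses $C_p$ transversally at a point $p(t)$ depending continuously on $t$, with $p(0)=p$. By Lemma~\ref{lem:tangent}(c), $p(t)$ stays in $\partial K$ until $H_t$ first meets $B_X$.

If $x_p<0$, then at $p(t)$ we have $z\geq t|x|$, hence $x^2\geq x_p^2/(1-bt^2)$ and $z\geq t|x_p|$. So $p(t)$ is unbounded as $t\to T$. Since $K$ is compact, there is a first $t_0\in(0,T)$ for which $H_{t_0}$ meets $B_X$.

\subsubsection*{Touching at one point}
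Let $\mathcal C$ be the open convex cone of affine functions on $\R^n$ that have the same strict sign as $z$ at every point of $B_X$. Then $z\in\mathcal C$ and $a_{t_0}\in\partial\mathcal C$. Every $a^*\in\partial\mathcal C$ vanishes somewhere on $B_X$, and distinct zeros $q\in B_X$ give distinct supporting hyperplanes $\{a\mid a(q)=0\}$ of $\mathcal C$ at $a^*$. Smooth points are dense in $\partial\mathcal C$. So there are functions $a^*\in\partial\mathcal C$, arbitrarily close to $a_{t_0}$, for which $H^*=\{a^*=0\}$ meets $B_X$ in exactly one point. By convexity, the hyperplanes $H^s=\{(1-s)z+sa^*=0\}$ miss $B_X$ for $0\leq s<1$.

The set $H\cap\mathcal R$ is open in $H\cap\partial K$, and it is non-empty by \eqref{eq:stable}. Choose distinct points $p_1,\dots,p_N$ in it, with $N\geq2$ and $x\neq0$ at each, such that $\bigcap_j\g_{p_j}=\g(H)$ even after any one of them is omitted. This is achieved by taking two nearby points for each space in a finite intersection defining $\g(H)$. The points $p_j(t_0)$ are distinct, because $p_j(t_0)$ determines both $C_{p_j}$ and the sign of $x_{p_j}$.

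Take $a^*$ close enough to $a_{t_0}$. Then $H^*$ meets $\Omega$, and the paths $s\mapsto p_j(st_0)$ perturb to continuous paths of transversal intersection points $q_j(s)\in C_{p_j}\cap H^s$, $0\leq s\leq1$. Here $q_j(0)=p_j$, and the endpoints $q_j(1)\in H^*$ are distinct. By Lemma~\ref{lem:tangent}(c), $q_j(s)\in A_X$ for $s<1$, and so $q_j(1)\in\partial K$. At most one endpoint belongs to $B_X$. For all the others, the same lemma gives $q_j(1)\in\mathcal R$ and $\g_{q_j(1)}=\g_{p_j}$.

At such an endpoint $H^*$ crosses an arc of $\partial K$ transversally, so $H^*$ meets $\Int K$. Thus $H^*\in\HH_\Omega$ and $\g(H^*)\subset\g(H)$. Since $H$ is minimal, so is $H^*$, and $X\in\g(H)=\g(H^*)$. By \eqref{eq:stable}, $H^*$ misses $B_X$, a contradiction. \qed

\subsection{Proof of Proposition~\ref{prop:global}}

We need two lemmas.

\begin{lemma}\label{lem:rational}
Let $X_1,\dots,X_r$ be rotation fields tangent on an open set $W\subset\partial K$. If an affine field $Y$ is a linear combination of them whose coefficients are rational functions on $\R^n$, then $Y$ is tangent on $W$.
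\end{lemma}

\begin{proof}
Write $\Delta Y=\sum_jP_jX_j$ with polynomials $P_j$ and $\Delta\neq0$. By Lemma~\ref{lem:tangent}(a), it suffices to find a smooth point of tangency in each non-empty open set $W'\subset W$. This is immediate unless $\Delta$ vanishes on $W'$.

In that case, let $P$ be a non-zero polynomial of least degree vanishing on some non-empty open set $W''\subset W'$. By minimality, $P$ is irreducible and $\nabla P\neq0$ at some point of $W''$. Near that point, $\partial K$ coincides with the smooth hypersurface $\{P=0\}$. The polynomial $X_jP$ vanishes on this piece. It is therefore divisible by $P$, since the common zeros of coprime polynomials have dimension at most $n-2$. Comparing degrees, $X_jP=c_jP$ with $c_j\in\R$. The flow of $X_j$ is periodic, so $c_j=0$. Hence $YP=0$, and $Y$ is tangent on this piece.
\end{proof}

\begin{lemma}\label{lem:through}
Let $\Lambda$ be a line through $p\in\partial K$, and let $W_2,\dots,W_{n-1}$ be non-empty open subsets of $\partial K$. Some $H\in\HH_\Omega$ passes through $p$, is transversal to $\Lambda$, and meets every $W_j$.
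\end{lemma}

\begin{proof}
Successively choose smooth points $q_j\in W_j$ outside the affine span of $\Lambda,q_2,\dots,q_{j-1}$, which has dimension $j-1\leq n-2$. The affine span $F$ of $p,q_2,\dots,q_{n-1}$ has codimension $2$. Exactly one hyperplane through $F$ contains $\Lambda$, and at most one supports $K$, since $q_2$ is smooth. Join $F$ to a point of $\Omega$ outside these hyperplanes.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:global}]
Suppose that every $\g(H)$, $H\in\HH_\Omega$, contains a non-global rotation field. Take one such field $X_0$ for a stable hyperplane. Then $A_{X_0}\neq\emptyset$ by \eqref{eq:stable}, and $B_{X_0}$ has non-empty interior.

We first find a point $p_1\in B_{X_0}\cap\overline{A_{X_0}}$ and a smooth open arc $\gamma\subset\partial K$ through $p_1$ along which $\g_p$ is constant. By Lemma~\ref{lem:through} and a small perturbation, some stable $H\in\HH_\Omega$ meets both $A_{X_0}$ and the interior of $B_{X_0}$. Let $X\in\g(H)$ be a rotation field and let $Z$ be its zero set. Let $V$ be the component of $A_X$ containing the connected set $H\cap\partial K$.

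The set $V\setminus Z$ is connected and dense in $V$. Indeed, suppose that $Z$ meets $V$. Near a common point, $\Int K$ is invariant under the rotations generated by $X$, and averaging over a trajectory shows that $Z$ meets $\Int K$. Radial projection from a point of $Z\cap\Int K$ then identifies $Z\cap\partial K$ with a great sphere of codimension $2$, which separates no connected open set.

Consequently $V\setminus Z$ meets both $A_{X_0}$ and $B_{X_0}$, and it contains a point $p_1\in B_{X_0}\cap\overline{A_{X_0}}$. By Lemma~\ref{lem:tangent}(c), a short arc of the trajectory of $X$ through $p_1$ serves as $\gamma$.

Next we construct non-global rotation fields $X_1,\dots,X_{n-1}$ and points $p_2,\dots,p_{n-1}\in\mathcal R$ such that
\begin{equation}\label{eq:chain}
X_j\in\g_{p_i}\quad(1\leq i\leq j\leq n-1),\qquad X_j\notin\g_{p_{j+1}}\quad(0\leq j\leq n-2).
\end{equation}
Suppose that $p_1,\dots,p_j$ have been chosen, where $j\leq n-1$. Apply Lemma~\ref{lem:through} to the tangent line of $\gamma$ at $p_1$. For $2\leq i\leq j$, take as $W_i$ a neighborhood of $p_i$ on which $\g_p$ is constant, and put $W_i=\partial K$ for $i>j$. After a small perturbation we get a stable $H\in\HH_\Omega$ meeting $\gamma$ and all $W_i$. By \eqref{eq:stable}, $\g(H)\subset\g_{p_1}\cap\dots\cap\g_{p_j}$. Choose a non-global rotation field $X_j\in\g(H)$. If $j<n-1$, choose $p_{j+1}\in\mathcal R\cap B_{X_j}$, using Lemma~\ref{lem:tangent}(a),(b).

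By \eqref{eq:chain} and Lemma~\ref{lem:rational}, no $X_j$ with $j\leq n-2$ is a combination of $X_{j+1},\dots,X_{n-1}$ with rational functions as coefficients. Also $X_{n-1}\neq0$. So the $n$ fields $X_0,\dots,X_{n-1}$ are linearly independent over the field of rational functions, and every constant field is such a combination of them. All $n$ fields are tangent on the non-empty open set obtained by intersecting $A_{X_0}$ with a small neighborhood of $p_1$. By Lemma~\ref{lem:rational}, every constant field is tangent there, which is absurd.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:ex}}

The known centrally symmetric examples \cite[\S2]{Montejano}, \cite[Proposition~4.5]{MRS} have radial functions that depend only on a quadratic form. We modify a ball in this way on just one of two antipodal caps.

\begin{proof}[Proof of part \textup{(a)}]
Let $q(\xi)=\sum_i\lambda_i\xi_i^2$ with $\lambda_1<\dots<\lambda_n$, and fix $c\in(\lambda_1,\lambda_2)$. The form $q-c\|\cdot\|^2$ is positive definite on $\{\xi_1=0\}$. Choose a smooth function $f$ with $f=0$ on $[c,\infty)$ and $f'<0$ on $(-\infty,c)$. On $\mathbb S^{n-1}$, put $\rho=1+\varepsilon f(q)$ where $\xi_1>0$, and $\rho=1$ elsewhere. This function is smooth and not even. For small $\varepsilon>0$ it is the radial function of a convex body $K$.

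Let $H$ be a linear hyperplane, and let $u_1,\dots,u_{n-1}$ be an orthonormal eigenbasis of $q|_H$ with eigenvalues $\mu_1\leq\dots\leq\mu_{n-1}$. For $j\geq2$, interlacing gives $\mu_j\geq\lambda_2>c$. The orthogonal reflection $r_j$ of $H$ with direction $u_j$ preserves $q$. If $\xi\in H$ is a unit vector with $q(\xi)<c$, then $q-c\|\cdot\|^2$ is negative on the whole segment from $\xi$ to $r_j\xi$. So the first coordinate does not change sign on that segment. Thus $r_2,\dots,r_{n-1}$ preserve $K\cap H$, and a product of $n-1-k$ of them is a reflection through a $k$-dimensional linear subspace.

A field $Y\in\Lie\Sym(K)$ is tangent to an open piece of the unit sphere, so it is linear and skew-symmetric. Its flow preserves $\rho$, so $Yq=0$ on an open set. Hence $Y$ commutes with $\operatorname{diag}(\lambda_1,\dots,\lambda_n)$, which forces $Y=0$. So the compact group $\Sym(K)$ is finite.
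\end{proof}

\begin{proof}[Proof of part \textup{(b)}]
Put $m=n-1-k\geq2$ and
$$K=\Big\{(\xi,\eta,y)\in\R^2\times\R^m\times\R^{k-1}\ \Big|\ \|\xi\|^4+\|\eta\|^4+\sum_iy_i^4\leq1\Big\}.$$
Every hyperplane $H$ is parallel to a line in $\R^2$ and to an $(m-1)$-dimensional subspace of $\R^m$. The linear orthogonal involution whose $(-1)$-eigenspace is their sum preserves both $K$ and $H$. Its fixed points in $H$ form a subspace of dimension $n-1-m=k$.

Every affine symmetry of $K$ is linear and preserves the defining quartic form. Write $Y\in\Lie\Sym(K)$ as a block matrix with respect to $\xi,\eta,y_1,\dots,y_{k-1}$. Different entries of this block matrix contribute terms of different multidegrees to the derivative of the form along $Y$. So $Y$ is block diagonal and skew-symmetric. Hence $\dim\Sym(K)=1+\binom m2<\binom{m+1}2=\dim\mathrm O(n-k)$, and $K$ is not a body of affine $k$-revolution.
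\end{proof}

\section{Concluding notes}\label{sec:notes}

\subsection{Compactness}

As noted in \cite[\S7]{AZ}, the unbounded convex set $\{(x,y,z)\in\R_+^3\mid xyz\geq1\}$ has affinely symmetric sections. It is preserved by hyperbolic rotations, which are generated by fields \eqref{eq:X} with $b>0$. Proposition~\ref{prop:elliptic} is the step at which boundedness excludes this behavior.

\subsection{Sections through one point}

The theorems of \cite{AZ} use only hyperplanes through a single point, so they are not formal consequences of ours. Theorem~\ref{thm:ex}(a) shows that in their setting the alignment hypothesis cannot simply be deleted, even if the point is not a center of $K$. In dimension $3$, Theorem~\ref{thm:main} shows that it can be deleted, together with the condition on the axes, once the point is replaced by any neighborhood of it.

In the example of Theorem~\ref{thm:ex}(a), the mirrors fix the common point of the sections. It is conjectured in \cite{ACJM} that one point suffices when the mirrors cannot all be chosen to fix it. We do not settle this refinement, since Claim~\ref{cl:const} uses all $n$ directions in which a hyperplane can move.

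\begin{thebibliography}{99}

\bibitem{APR} P.W.~Aitchison, C.M.~Petty, and C.A.~Rogers, \emph{A convex body with a false centre is an ellipsoid}, Mathematika \textbf{18} (1971), 50--59.

\bibitem{ACJM} M.A.~Alfonseca, M.~Cordier, J.~Jer\'onimo-Castro, and E.~Morales-Amaya, \emph{Characterization of the sphere and of bodies of revolution by means of Larman points}, Adv. Geom. \textbf{24} (2024), 247--262.

\bibitem{AZ} M.A.~Alfonseca and B.~Zawalski, \emph{On Bezdek's conjecture for high-dimensional convex bodies with an aligned center of symmetry}, arXiv:2501.06337.

\bibitem{ABM} J.L.~Arocha, J.~Bracho, and L.~Montejano, \emph{Reflections of convex bodies and their sections}, arXiv:2208.03221.

\bibitem{BHJM} G.~Bor, L.~Hern\'andez-Lamoneda, V.~Jim\'enez-Desantiago, and L.~Montejano, \emph{On the isometric conjecture of Banach}, Geom. Topol. \textbf{25} (2021), 2621--2642.

\bibitem{Brunn} H.~Brunn, \emph{\"Uber Curven ohne Wendepunkte}, Habilitationsschrift, M\"unchen, 1889.

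\bibitem{IMN} S.~Ivanov, D.~Mamaev, and A.~Nordskova, \emph{Banach's isometric subspace problem in dimension four}, Invent. Math. \textbf{233} (2023); arXiv:2204.00936.

\bibitem{JMM} J.~Jer\'onimo-Castro, L.~Montejano, and E.~Morales-Amaya, \emph{Only solid spheres admit a false axis of revolution}, J. Convex Anal. \textbf{18} (2011).

\bibitem{Larman} D.G.~Larman, \emph{A note on the false centre problem}, Mathematika \textbf{21} (1974), 216--227.

\bibitem{Montejano} L.~Montejano, \emph{Two applications of topology to convex geometry}, Proc. Steklov Inst. Math. \textbf{247} (2004), 164--167.

\bibitem{Morales} E.~Morales-Amaya, \emph{Convex bodies with sections with hyperplanes of symmetry}, arXiv:2509.17326.

\bibitem{MRS} S.~Myroshnychenko, D.~Ryabogin, and C.~Saroglou, \emph{Star bodies with completely symmetric sections}, Int. Math. Res. Not. (2019), no.~10, 3015--3031.

\bibitem{Schneider} R.~Schneider, \emph{Convex bodies: the Brunn--Minkowski theory}, 2nd ed., Cambridge University Press, 2014.

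\bibitem{Zawalski} B.~Zawalski, \emph{On star-convex bodies with rotationally invariant sections}, Beitr. Algebra Geom. \textbf{65} (2024).

\end{thebibliography}

\end{document}
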